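# The longest cycle of a supercritical random graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the asymptotic length of the longest cycle and of the longest path in the sparse supercritical Erdős–Rényi graph. If $\varepsilon\to0$ and $\varepsilon^3n\to\infty$, both lengths in $G(n,(1+\varepsilon)/n)$ are asymptotic to $\big(\frac34+\frac{\pi}{2\sqrt3}\big)\varepsilon^2n$. For every fixed $c>1$, both lengths in $G(n,c/n)$ are asymptotic to $f(c)n$, where $f$ is continuous and is given by an explicit variational formula. Previously, neither limit was known to exist, except in the second case when $c\ge20$.

## 1. Introduction

Let $L(G)$ and $L_{\rm p}(G)$ be the lengths of a longest cycle and a longest path of $G$, so that $L\le L_{\rm p}+1$. We write whp for "with probability tending to 1".

### Known results

Rasendrahasina, Rasoanaivo and Ravelomanana [20] studied the largest block of a random graph below and inside the critical window. Below the window all 2-connected subgraphs are whp cycles, so their parameter is the length of the longest cycle. Above the window, finding $L$ is a global optimisation problem. Its study goes back to a conjecture of Erdős, proved by Ajtai, Komlós and Szemerédi [1], that $L(G(n,c/n))$ is linear in $n$ for every $c>1$. The best previous results are as follows.

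* **$p=(1+\varepsilon)/n$, with $\varepsilon\to0$ and $\varepsilon^3n\to\infty$.** Łuczak [18] showed that $L/(\varepsilon^2n)$ lies asymptotically between $4/3$ and $2$. Kemkes and Wormald [16] lowered the upper bound to $1.7395$, and Anastos [4] raised the lower bound to $1.581$. Finding the right constant is Open Question 5.1.3 in Krivelevich's 2026 lecture notes [17].
* **$p=c/n$, with $c$ fixed.** Frieze [12] found the asymptotics as $c\to\infty$. Anastos and Frieze [7] proved that $L/n$ converges when $c$ is sufficiently large, and Anastos [5] extended this to $c\ge20$. A central limit theorem holds in the same range [6].

### New results

**Theorem 1.** Let $\varepsilon\to0$ and $\varepsilon^3n\to\infty$, and let $G=G(n,(1+\varepsilon)/n)$. Then $L(G)/(\varepsilon^2n)$ and $L_{\rm p}(G)/(\varepsilon^2n)$ converge in probability to
$$\kappa=\frac34+\frac{\pi}{2\sqrt3}=1.65689\ldots$$

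The 2-core has $(2+o(1))\varepsilon^2n$ vertices, so a longest cycle covers about $82.8\%$ of it.

To state the result for fixed $c$, define for $0\le a\le b$
$$g(a,b)=ae^{-b},\qquad g(b,a)=(1+a)e^{-a}-e^{-b},$$
$$\Phi(a,b)=\Phi(b,a)=2-(2+a)e^{-a}-ae^{-b}.$$
For an integer $m\ge0$, let $\mathcal S_m(c)$ be the set of sequences $c=s_0=s_1\ge s_2\ge\dots\ge s_{2m+1}\ge0$ that satisfy
$$s_{j+2}=c\,g(s_j,s_{2m+1-j})\qquad(0\le j\le 2m-1).\tag{1}$$
This set is compact, and we shall see that it is nonempty. Put
$$A(s)=\frac14\sum_{j=0}^{2m+1}\Phi(s_j,s_{2m+1-j})-\frac1{4c}\sum_{j=0}^{2m-1}s_{j+2}\,s_{2m+1-j},\qquad f_m(c)=\min_{s\in\mathcal S_m(c)}A(s).$$

**Theorem 2.** As $m\to\infty$, the functions $f_m$ decrease to a continuous function $f$ on $(1,\infty)$. The convergence is exponentially fast, uniformly on compact sets. For every fixed $c>1$, both $L(G(n,c/n))/n$ and $L_{\rm p}(G(n,c/n))/n$ converge in probability to $f(c)$.

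The first approximation, $f_0(c)=1-(1+c)e^{-c}$, is the expression in Frieze's theorem [12].

**Corollary 3.** We have $f(1+\varepsilon)\sim\kappa\varepsilon^2$ as $\varepsilon\downarrow0$. If $n^{2/3}\ll s\ll n$, the uniform random graph with $n/2+s$ edges has $L=(3+2\pi/\sqrt3+o_p(1))s^2/n$.

*Proof.* Given $\varepsilon_j\downarrow0$, choose $n_j$ increasing so fast that $\varepsilon_j^3n_j\to\infty$ and the error in Theorem 2 at $(n_j,1+\varepsilon_j)$ is $o_p(\varepsilon_j^2)$. Theorem 1 then gives the first claim. For the second, sandwich the graph between two binomial random graphs with $\varepsilon=(1\pm\delta)2s/n$, and let $\delta\to0$. ∎

### Method and credit

We replace the longest cycle problem by a linear programme in which loose ends are allowed but penalised. Section 2 rounds its solutions to long paths and joins the paths by sprinkling. Section 3 solves the programme on locally tree-like graphs. A fixed point of a distributional recursion supplies both a primal and a dual solution, so no uniqueness or correlation decay is needed. Section 4 solves the recursion exactly near the critical point. Section 5 treats fixed $c$, where the main additional task is to prove that $f$ is continuous.

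The unpenalised recursion is the zero-temperature form of the non-rigorous cavity equations of Marinari and Semerjian [19]. Stationary messages on a limiting tree come from Aldous's objective method [2, 3]; see also [13]. Penalised relaxations of matching problems were used by Wästlund [22]. For the link between message passing and linear programming duality, see [8]. The use of the weighted kernel goes back to Łuczak [18], and Anastos [4] also joins heavy paths using reserved edges.

## 2. A linear programme for long cycles

Let $H$ be a finite multigraph with edge weights $w_e\ge0$. Each edge consists of two half-edges $h,\bar h$, and we write $w_h=w_{\bar h}$ for its weight. Let $\partial v$ be the set of half-edges at $v$.

Call a set *admissible* if it has 0 or 2 elements. Let $P_v\subset\mathbb R^{\partial v}$ be the convex hull of the indicator vectors of the admissible subsets of $\partial v$. For $0\le K<\infty$, define
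$$F_K(x)=\sum_h\frac{w_h}2x_h-K\sum_{e=\{h,\bar h\}}|x_h-x_{\bar h}|,\qquad \mathrm{LP}_K(H,w)=\max_{x\in\prod_vP_v}F_K(x).$$
The value is nondecreasing in $w$, nonincreasing in $K$, and homogeneous of degree one in $(K,w)$.

For a finite real vector $y$, let $y_{(1)}\ge y_{(2)}$ be its two largest entries, with missing entries equal to $-\infty$. Write $y(S)=\sum_{i\in S}y_i$, and set
$$\Gamma(y)=\max_{S\text{ admissible}}y(S)=(y_{(1)}+y_{(2)})_+,\qquad \psi(y)=\min(y_{(1)},-y_{(2)}).$$

Suppose that $\lambda_{\bar h}=-\lambda_h$ and $|\lambda_h|\le K$ for all $h$. Then $F_K(x)\le\sum_h(w_h/2+\lambda_h)x_h$, which gives the dual bound
$$\mathrm{LP}_K(H,w)\le\sum_v\Gamma\big((w_h/2+\lambda_h)_{h\in\partial v}\big).\tag{2}$$

Let $\nu(H)$ be the maximum number of edge-disjoint cycles in $H$, where loops and double edges count as cycles.

**Lemma 4 (rounding).** There is a $0/1$ vector $x\in\prod_vP_v$ with $F_K(x)\ge \mathrm{LP}_K(H,w)-K\nu(H)$.

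*Proof.* Let $x$ be an extreme point of the compact convex set of maximisers. Call $h$ *fractional* if $0<x_h<1$, and let $n_v$ be the number of fractional half-edges at $v$. Let $Q_v$ be the smallest face of $P_v$ containing $x_v=(x_h)_{h\in\partial v}$, and let $W_v$ be the linear space parallel to $Q_v$.

Two disjoint pairs are not adjacent vertices of $P_v$, because
$$(\mathbf e_1+\mathbf e_2)+(\mathbf e_3+\mathbf e_4)=(\mathbf e_1+\mathbf e_3)+(\mathbf e_2+\mathbf e_4).$$
Hence every one-dimensional face of $P_v$ has direction $\mathbf e_i\pm\mathbf e_j$. Choose a basis of $W_v$ among the directions of the one-dimensional faces of $Q_v$. The coordinates that are nonconstant on $Q_v$ are exactly the fractional ones. Therefore $\dim W_v\ge n_v/2$, with equality only if the basis vectors have disjoint supports.

Let $t$ be the number of edges with $x_h=x_{\bar h}\in(0,1)$. Then
$$t\le\sum_vn_v/2\le\sum_v\dim W_v.$$
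If $t<\sum_v\dim W_v$, there is a nonzero $z\in\bigoplus_v W_v$ with $z_h=z_{\bar h}$ on these $t$ edges. For small $|\tau|$, the point $x+\tau z$ is feasible and $F_K(x+\tau z)$ is affine in $\tau$, hence constant. This contradicts extremality.

So equality holds throughout. Every fractional $h$ has $x_h=x_{\bar h}$, and the basis vectors split the fractional half-edges at each $v$ into pairs $\{i,j\}$ of two types:

* Type I has direction $\mathbf e_i+\mathbf e_j$. Then $0$ and $\mathbf e_i+\mathbf e_j$ lie in $Q_v$, and $x_i=x_j$ on $Q_v$.
* Type II has direction $\mathbf e_i-\mathbf e_j$. Then $x_i+x_j=1$ on $Q_v$.

We claim that every $0/1$ reassignment of the fractional coordinates at $v$ that respects these relations is admissible. If all pairs have type II, the coordinate sum remains 2. If $\{i,j\}$ has type I, then $0\in Q_v$, so no coordinate equals 1 and there is no pair of type II. A second pair $\{k,l\}$ of type I would force $\mathbf e_i+\mathbf e_k\in Q_v$, contradicting $x_i=x_j$. This proves the claim.

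The pairings at the vertices decompose the fractional edges into edge-disjoint closed trails. There are at most $\nu(H)$ of these. On each trail, drop the relation $x_h=x_{\bar h}$ at one edge. The remaining relations express all values on the trail as $\tau$ or $1-\tau$, for a single parameter $\tau$. Move $\tau$ to 0 or 1, whichever does not decrease $\sum_h w_hx_h$. The penalty increases by at most $K$ per trail. ∎

**Lemma 5.** Suppose the weights are positive integers, and obtain $G$ from $H$ by replacing each edge $e$ by a path of length $w_e$.

(a) For every $K$, $\ L_{\rm p}(G)\le \mathrm{LP}_K(H,w)+2K+2\max_ew_e$.

(b) For every integer $\ell\ge1$, $G$ contains disjoint paths with $\ell$ vertices each, whose total number of vertices is at least
$$\mathrm{LP}_\ell(H,w)-2\ell\,\nu(H)-\sum_e(w_e-\ell)_+ .$$

*Proof.* (a) Take a path in $G$. At each vertex of $H$ interior to the path, select the two half-edges that the path uses. At most two edges have exactly one selected half. The fully selected edges cover the path, except possibly for two end pieces, each lying within one subdivided edge.

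(b) Take $x$ from Lemma 4 with $K=\ell$, and suppose that $r$ edges have exactly one selected half. Let $S$ consist of the vertices with $x_v\ne0$ and the fully selected edges. Its components are $r/2$ paths, possibly trivial, and at most $\nu(H)$ cycles. Also
$$F_\ell(x)\le w(S)-\ell r/2+\sum_e(w_e-\ell)_+ .$$
A component of weight $W$ gives a path in $G$ with at least $W$ vertices. Cutting it into $\ell$-vertex paths wastes fewer than $\ell$ vertices. So we cover at least $w(S)-\ell(r/2+\nu(H))$ vertices, which proves (b). ∎

The next lemma uses the depth-first search argument of [9].

**Lemma 6 (sprinkling).** Fix $0<\delta<1/10$. Let $\ell\ge1/\delta$ and $s=\lfloor\delta\ell\rfloor$. Suppose a graph $G$ on $[n]$ contains disjoint trees $T_1,\dots,T_r$, where $T_i$ contains an $\ell$-vertex path $R_i$. Let $A_i$ (respectively $B_i$) be the set of vertices of $T_i$ whose nearest point of $R_i$, within $T_i$, is among the first (respectively last) $s$ vertices of $R_i$. Suppose that
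$$|A_i|,|B_i|\ge a\ \text{ for all }i,\qquad qa^2r\ge2\delta^{-2},\qquad r\to\infty .$$
Then whp $L(G\cup G(n,q))\ge(1-6\delta)r\ell$.

*Proof.* Draw an arc $i\to j$ if $G(n,q)$ has an edge between $B_i$ and $A_j$. Let $k=\lceil\delta r\rceil$. With failure probability at most $4^re^{-qa^2k^2}\le(4e^{-2})^r$, there is an arc from every $k$-subset of $[r]$ to every disjoint $k$-subset.

Run depth-first search on this digraph. At some moment the sets of finished and unvisited vertices have equal size. No arc goes from the first set to the second, so both have fewer than $k$ elements. The stack is then a directed path with at least $r-2(k-1)$ vertices. An arc from its last $k$ vertices to its first $k$ vertices closes a directed cycle with at least $r-4(k-1)\ge(1-4\delta)r$ vertices.

Follow this cycle, crossing each of its trees from $A_i$ to $B_i$. Each crossing uses at least $(1-2\delta)\ell$ vertices. ∎

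## 3. Solving the programme on locally tree-like graphs

Let $D$ be a nonnegative integer random variable with mean $d\in(0,\infty)$. Define $\hat D$ by $\mathbb P(\hat D=k)=(k+1)\mathbb P(D=k+1)/d$. Let $T$ be the Galton–Watson tree whose root $o$ has offspring law $D$ and whose other vertices have offspring law $\hat D$.

Let $H=H_n$ be random multigraphs with $N\to\infty$ vertices. Assume that they converge locally in probability to $T$, and that their average degree tends to $d$ in probability. This holds for $G(n,c/n)$, with $D$ and $\hat D$ both Poisson$(c)$. It also holds for configuration models whose degree distribution and mean degree converge [14].

Give the edges of $H$ and $T$ independent weights, distributed as a variable $w\ge0$ of finite variance. Let $\varphi(v)$ be a measurable function of the weighted ball of a fixed radius around $v$, with $|\varphi(v)|\le C\sum_{h\in\partial v}(1+w_h)$. Then
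$$\frac1N\sum_{v\in H}\varphi(v)\to\mathbb E\,\varphi(o)\quad\text{in probability}.\tag{3}$$
For bounded $\varphi$, this follows from local convergence and Chebyshev's inequality conditional on $H$. The general case follows by truncation, since convergence of the average degree gives uniform integrability.

By (3), for each fixed $R$ only $o_p(N)$ edges lie on cycles of length at most $R$. At most $|E(H)|/R$ edge-disjoint cycles can be longer than $R$. Hence
$$\nu(H)=o_p(N).\tag{4}$$

For $K\in[0,\infty]$, write $[t]_K=\max(-K,\min(t,K))$. Given a law $\mu$ on $[-\infty,\infty)$, let $X,X'\sim\mu$ and $w$ be independent, and put
$$M=[w/2+X]_K,\qquad M'=[w/2+X']_K,\qquad Y=w/2+M.$$
Let $Y_1,Y_2,\dots$ be independent copies of $Y$, independent of $D$ and $\hat D$. Call $\mu$ a *$K$-fixed point* if $\psi(Y_1,\dots,Y_{\hat D})$ has law $\mu$. Define
$$B(\mu)=\mathbb E\,\Gamma(Y_1,\dots,Y_D)-\frac d2\,\mathbb E(M+M')_+ .$$

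**Proposition 7.** Let $\mu$ be a $K$-fixed point.

(a) Let $K<\infty$. Then $\mathrm{LP}_K(H,w)/N\le B(\mu)+o_p(1)$. If $w$ has no atoms, then for every finite $K'\ge K$,
$$\mathrm{LP}_{K'}(H,w)/N\ge B(\mu)-d(K'-K)\,\mathbb P(M=K)-o_p(1).$$

(b) Let $K=\infty$ and $D\equiv3$. Suppose that $\mathbb E|X|<\infty$ and that $w$ has no atoms. Then
$$B(\mu)=\tfrac32\,\mathbb E\big[w\,\mathbf 1\{w+X+X'>0\}\big].$$
For every finite $K'$ we have $\mathrm{LP}_{K'}(H,w)/N\ge B(\mu)-o_p(1)$. For every $\delta>0$ there is a finite $K'$ such that whp $\mathrm{LP}_{K'}(H,w)/N\le B(\mu)+\delta$.

The proof rests on an inequality at a single vertex. For a real vector $y$, put
$$b_i=\max_{S\ni i}y(S)-\max_{S\not\ni i}y(S)=y_i+\psi\big((y_j)_{j\ne i}\big),$$
where the maxima are over admissible sets.

**Lemma 8.** Let $S^*$ be an admissible set maximising $y(S)$. Suppose that each real number $\beta_i$ lies between $0$ and $b_i$, inclusive. Then $S^*$ also maximises $(y-\beta/2)(S)$, and
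$$\Gamma(y-\beta/2)=\Gamma(y)-\tfrac12\sum_i(\beta_i)_+ .$$

*Proof.* We have $b_i\ge0$ on $S^*$ and $b_i\le0$ off $S^*$. Thus $\beta(S^*)=\sum_i(\beta_i)_+$ and $\beta(S^*)-\beta(S)=\sum_{i\in S\triangle S^*}|\beta_i|$. It suffices to show that every admissible $S$ satisfies
$$\tfrac12\sum_{i\in S\triangle S^*}|b_i|\le y(S^*)-y(S).$$
For each $i\in S\triangle S^*$ we have $|b_i|\le y(S^*)-y(S)$. This settles the case $|S\triangle S^*|=2$. In the only other nontrivial case, we may write $S^*=\{1,2\}$ and $S=\{3,4\}$. Add the inequalities for $\{1,4\}$ and $\{2,3\}$. ∎

*Proof of Proposition 7.*

**Step 1: messages on $T$.** We construct a message $X_{vu}$ from each vertex $v$ to each neighbour $u$, such that
$$M_{vu}=[w_{vu}/2+X_{vu}]_K,\qquad X_{vu}=\psi\big((w_{zv}/2+M_{zv})_{z\sim v,\ z\ne u}\big).\tag{5}$$
Let the vertices at depth $R$ send independent $\mu$-distributed messages to their parents, and compute the upward messages above them by (5). Since $\mu$ is a fixed point, these laws are consistent in $R$. Kolmogorov's theorem gives all the upward messages, and (5) then determines the downward ones.

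Two properties follow from the construction and the fixed-point equation.

* **(P1)** Let $v$ be $o$ or a child of $o$, and let $R\ge2$. Given the weighted $R$-ball around $v$, the messages sent towards $v$ by the vertices at distance $R$ are independent with law $\mu$.
* **(P2)** By size-biasing $D$, for nonnegative or integrable $\varphi$,
$$\mathbb E\sum_{u\sim o}\varphi(w_{ou},X_{ou},X_{uo})=d\,\mathbb E\,\varphi(w,X,X').$$
In particular, this expectation is unchanged when the two messages are exchanged.

**Step 2: dual and primal solutions on $T$.** Put
$$y_{vu}=\frac{w_{vu}}2+M_{uv},\quad b_{vu}=y_{vu}+X_{vu},\quad \beta_{vu}=M_{vu}+M_{uv},\quad \lambda_{vu}=\frac{M_{uv}-M_{vu}}2 .$$
Writing $Z=w_{vu}/2+X_{vu}$, we have $b_{vu}=Z-(-M_{uv})$ and $\beta_{vu}=[Z]_K-[-M_{uv}]_K$. The map $[\cdot]_K$ is nondecreasing and 1-Lipschitz, so $\beta_{vu}$ lies between $0$ and $b_{vu}$. Also $y_{vu}-\beta_{vu}/2=w_{vu}/2+\lambda_{vu}$. Lemma 8 and (P2) give
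$$\mathbb E\,\Gamma\big((w_{ou}/2+\lambda_{ou})_{u\sim o}\big)=B(\mu).\tag{6}$$

Now suppose that $w$ has no atoms. The weight $w_{vu}$ is independent of $(X_{vu},X_{uv})$, and $b_{vu}$ is either $-\infty$ or strictly increasing in $w_{vu}$. Hence $b_{vu}\ne0$ almost surely. It follows that $x_{vu}=\mathbf 1\{b_{vu}>0\}$ is the indicator of the maximising set $S^*$ at $v$. In particular $x_v\in P_v$.

Suppose that $x_{vu}=1$ and $x_{uv}=0$. The number $\beta_{vu}=\beta_{uv}$ is both nonnegative and nonpositive, so it vanishes. Therefore $Z>-M_{uv}=M_{vu}=[Z]_K$. This forces $K<\infty$, $M_{vu}=K$ and $\lambda_{vu}=-K$. Consequently the quantity
$$\xi=\tfrac12\,\mathbb E\sum_{u\sim o}|x_{ou}-x_{uo}|$$
is at most $d\,\mathbb P(M=K)$ if $K<\infty$, and is zero if $K=\infty$. With the convention $\infty\cdot0=0$, every edge satisfies
$$\lambda_{vu}x_{vu}+\lambda_{uv}x_{uv}=-K|x_{vu}-x_{uv}|.$$
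By Lemma 8, $x_o$ attains the maximum inside (6). Using the symmetry in (P2), we obtain
$$B(\mu)=\mathbb E\sum_{u\sim o}\frac{w_{ou}}2x_{ou}-K\xi.\tag{7}$$
When $K=\infty$ we have $b_{ou}=w_{ou}+X_{ou}+X_{uo}$, so (7) is the formula for $B(\mu)$ in (b).

**Step 3: transfer to $H$.** Fix $R\ge2$. If the $R$-ball around a vertex $v$ is a tree, feed independent $\mu$-messages into it from the vertices at distance $R$. Compute $M_{vu}$ and $x_{vu}$ for the neighbours $u$ of $v$, and average over the inputs. Call the averages $M^R_{vu}$ and $x^R_{vu}$. If the ball is not a tree, set them to zero. Put $\lambda^R_{vu}=(M^R_{uv}-M^R_{vu})/2$.

These are local functions of the weighted graph. The vector $\lambda^R$ is antisymmetric and bounded by $K$. If $w$ has no atoms, then $x^R_v\in P_v$ almost surely, by convexity.

On $T$, for $v$ equal to $o$ or a child of $o$, (P1) identifies $M^R_{vu}$ and $x^R_{vu}$ as conditional expectations given the weighted $R$-ball around $v$. By martingale convergence, as $R\to\infty$ they tend almost surely and in $L^1$ to the conditional expectations of $M_{vu}$ and $x_{vu}$ given the whole weighted tree. Sums over the neighbours of $o$ also converge in $L^1$, because either the terms are bounded or $D\equiv3$. Jensen's inequality and (6) give
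$$\limsup_{R\to\infty}\ \mathbb E\,\Gamma\big((w_{ou}/2+\lambda^R_{ou})_{u\sim o}\big)\le B(\mu).$$
For $K<\infty$, the upper bound now follows from (2) and (3). For $K=\infty$, first choose $R$ large, and then use $[\lambda^R]_{K'}$ in (2). By dominated convergence, the truncation changes the expectation arbitrarily little when $K'$ is large.

Finally, suppose that $w$ has no atoms. By (3), $F_{K'}(x^R)/N$ converges in probability to
$$\mathbb E\sum_{u\sim o}\Big(\frac{w_{ou}}2x^R_{ou}-\frac{K'}2|x^R_{ou}-x^R_{uo}|\Big).$$
By Jensen's inequality, the limit of this expression as $R\to\infty$ is at least $\mathbb E\sum_{u\sim o}w_{ou}x_{ou}/2-K'\xi$. Together with (7), this proves both lower bounds. ∎

## 4. Proof of Theorem 1

### 4.1 An exact fixed point

**Lemma 9.** Let $D\equiv3$, and let $w$ be exponential with mean 1. There is an integrable $\infty$-fixed point $\mu$ with $B(\mu)=\frac34\kappa$.

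*Proof.* For $t\ge0$, put
$$P(t)=\frac{3e^t}{1+3e^{2t}},\qquad Q(t)=\frac1{1+3e^{2t}} .$$
Both functions decrease to 0, and $P(0)+Q(0)=1$. So there is an integrable continuous random variable $Y$ with $\mathbb P(Y>t)=P(t)$ and $\mathbb P(Y<-t)=Q(t)$ for $t\ge 0$. Direct calculation gives
$$P'+P=2PQ,\qquad Q'=Q-P^2-Q^2,\qquad Q(1-Q)=P^2/3.\tag{8}$$

Let $\mu$ be the law of $X=\psi(Y_1,Y_2)$, where $Y_1,Y_2$ are independent copies of $Y$. For $t\ge0$,
$$\mathbb P(X>t)=2P(t)Q(t),\qquad \mathbb P(X<-t)=P(t)^2+Q(t)^2 .$$
By (8), the bounded continuous function $S(t)=\mathbb P(Y>t)$ satisfies $S'(t)+S(t)=\mathbb P(X>t)$ on both half-lines. Hence
$$S(t)=\int_0^\infty e^{-u}\,\mathbb P(X>t-u)\,du .$$
Thus $w+X$ has the law of $Y$, and $\mu$ is an $\infty$-fixed point.

The sum of two independent copies of $w$ has density $ue^{-u}$. Therefore
$$\mathbb E\big[w\mathbf 1\{w+X+X'>0\}\big]=\mathbb P(Y_1+Y_2>0)=2\,\mathbb P(Y_1>|Y_2|)=2\int_0^\infty(1-P-Q)(-P')\,dt .$$
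By (8), $2Q=1-\sqrt{1-4P^2/3}$. Substituting $p=P(t)$, the last expression becomes
$$\int_0^{3/4}\Big(1-2p+\sqrt{1-4p^2/3}\Big)dp=\frac38+\frac{\pi}{4\sqrt3}=\frac\kappa2 .$$
Proposition 7(b) now gives $B(\mu)=\frac34\kappa$. ∎

### 4.2 The structure of the giant component

We use two published results. Both assume that $\varepsilon\to0$ and $\varepsilon^3n\to\infty$.

**Fact A** (Ding, Kim, Lubetzky and Peres [11, Theorem 2]). Let $\rho<1$ satisfy $\rho e^{-\rho}=(1+\varepsilon)e^{-(1+\varepsilon)}$. Every graph property that holds whp in the following model holds whp for the largest component of $G(n,(1+\varepsilon)/n)$.

1. Sample $\Lambda\sim\mathcal N(1+\varepsilon-\rho,\frac1{\varepsilon n})$. Take $n$ independent Poisson$(\Lambda)$ variables, conditioned so that those which are at least 3 have even sum. Let $H$ be the random multigraph (configuration model) whose degrees are the values that are at least 3.
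2. Replace the edges of $H$ by paths of independent lengths $\ell_e$, where $\mathbb P(\ell_e>k)=\rho^k$ for $k\ge0$.
3. Attach an independent Poisson$(\rho)$ Galton–Watson tree to every vertex.

**Fact B.** Whp every component of $G(n,(1+\varepsilon)/n)$ other than the largest is a tree or is unicyclic [15, Chapter 5]. Whp every component has diameter $O(\varepsilon^{-1}\log(\varepsilon^3n))$ [21].

In the model, $1-\rho\sim\varepsilon$ and $\Lambda=(2+o_p(1))\varepsilon$. So $H$ has $N=(\frac43+o_p(1))\varepsilon^3n$ vertices. The vertices of degree at least 4 have total degree $O_p(\varepsilon^4n)=o_p(N)$. Thus Section 3 applies with $D\equiv3$.

Put $\sigma=-\log\rho\sim\varepsilon$. We may take $\ell_e=\lceil w_e/\sigma\rceil$, where the $w_e$ are independent exponentials of mean 1. For the fixed point of Lemma 9,
$$B(\mu)N/\sigma=(\kappa+o_p(1))\varepsilon^2n.\tag{9}$$

### 4.3 The upper bound

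The diameter bound in Fact B is $o(\varepsilon^2n)$. In a tree or a unicyclic graph, the longest path is at most a constant times the diameter. A path in the largest component has at most two pieces outside the 2-core, and each is a geodesic. It therefore suffices to bound paths in the 2-core of the largest component. By Fact A we may do this in the model.

Fix $\delta>0$, and take $K'$ from the upper bound in Proposition 7(b). Rounding the weights up increases the programme by at most $N$. By Lemma 5(a) with penalty $K'/\sigma$, every path in the 2-core has length at most
$$\sigma^{-1}\mathrm{LP}_{K'}(H,w)+N+2K'/\sigma+2\max_e\ell_e .$$
Since $\max_e\ell_e=O_p(\sigma^{-1}\log N)$, this is at most $(B(\mu)+\delta+o_p(1))N/\sigma$. As $\delta$ is arbitrary, (9) gives $L_{\rm p}(G)\le(\kappa+o_p(1))\varepsilon^2n$.

### 4.4 The lower bound

Fix $0<\delta<1/10$. Put $\varepsilon_1=(1-\delta)\varepsilon$, $q=\delta\varepsilon/n$ and $K=10\delta^{-5}$. We may assume that $G$ contains the union of independent copies of $G(n,(1+\varepsilon_1)/n)$ and $G(n,q)$.

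Consider the model of Fact A with parameter $\varepsilon_1$, and put $\ell=\lfloor K/\sigma\rfloor$. By monotonicity, Proposition 7(b) and (9),
$$\mathrm{LP}_\ell(H,(\ell_e))\ge\sigma^{-1}\mathrm{LP}_K(H,w)\ge(\kappa-o_p(1))\varepsilon_1^2n .$$
By (4), $\ell\,\nu(H)=o_p(\varepsilon_1^2n)$. Also
$$\sum_e(\ell_e-\ell)_+\le\sum_e\big(\sigma^{-1}(w_e-K)_++2\big)=(2e^{-K}+o_p(1))\varepsilon_1^2n .$$
So by Lemma 5(b), whp the 2-core contains at least $(\kappa-\delta)\varepsilon_1^2n/\ell$ disjoint $\ell$-vertex paths.

Choose these paths before exposing the attached trees, and then extend each path by the trees attached to its vertices. Let $s=\lfloor\delta\ell\rfloor$, and define $A_i,B_i$ as in Lemma 6. Their sizes are independent, with mean $s/(1-\rho)$ and variance $s\rho/(1-\rho)^3$. Put
$$a=\frac{s}{2(1-\rho)}\sim\frac{\delta K}{2\varepsilon_1^2}.$$
By Chebyshev's inequality, each size is less than $a$ with probability at most $(4+o(1))/(\delta K)<\delta/4$. Hence whp at least
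$$r=\big\lfloor(1-\delta)(\kappa-\delta)\varepsilon_1^2n/\ell\big\rfloor\ge\varepsilon_1^3n/K$$
of the extended paths have $|A_i|,|B_i|\ge a$. By Fact A, $G(n,(1+\varepsilon_1)/n)$ also whp contains $r$ such trees.

Now $r\to\infty$ and $qa^2r\ge(1-o(1))\delta^3K/4>2\delta^{-2}$. Lemma 6 gives, whp,
$$L(G)\ge(1-o(1))(1-6\delta)(1-\delta)^3(\kappa-\delta)\,\varepsilon^2n .$$
Since $\delta$ is arbitrary and $L\le L_{\rm p}+1$, Theorem 1 follows. ∎

## 5. Proof of Theorem 2

In this section $G=G(n,c/n)$, the variables $D$ and $\hat D$ are Poisson$(c)$, and $K=m/2$. Weights equal 1 unless stated otherwise.

### 5.1 The value of the programme

**Lemma 10.** For each $m\ge0$, $\ \mathrm{LP}_{m/2}(G,1)/n\to f_m(c)$ in probability. The function $f_m$ is continuous. Moreover, some $s\in\mathcal S_m(c)$ satisfies
$$0\le f_m(c)-f_{m+1}(c)\le s_{2m+1}/2 .$$

*Proof.* **Existence of the limit.** Perturb the weights to $w=1+\eta U$, where $U$ is uniform on $[0,1]$ and $0<\eta\le1$. For any penalty, this changes the programme by at most $\eta n$.

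The fixed-point map acts on probability laws on the compact space $\{-\infty\}\cup[-K-1,K+1]$. It is weakly continuous, jointly in the law and in $\eta\in[0,1]$, and so is $B$. The Schauder–Tychonoff theorem gives a fixed point $\mu_\eta$ for each $\eta$. Along some sequence $\eta\to0$, these converge to a $K$-fixed point $\mu^*$ for unit weights.

Apply Proposition 7(a) to $\mu_\eta$, and let $\eta\to0$ along this sequence. We obtain
$$\mathrm{LP}_K(G,1)/n\to B(\mu^*)\quad\text{in probability}.$$
Since $\{K\}$ is closed, the portmanteau theorem also gives
$$\mathrm{LP}_{K+1/2}(G,1)/n\ge B(\mu^*)-\tfrac c2\,\mathbb P_{\mu^*}(M=K)-o_p(1).\tag{10}$$
The upper bound in Proposition 7(a) holds for every $K$-fixed point. Hence $B(\mu^*)$ is the minimum of $B$ over all of them.

**Identification of the limit.** Let $\mu$ be any $K$-fixed point. Here $Y$ is $1+X$ truncated to $[\frac12-K,\frac12+K]$. Put $a(t)=c\,\mathbb P(Y>t)$. The points $Y_1,\dots,Y_D$ form a Poisson process with mean number $a(t)$ of points above $t$.

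If $\Pi$ is a Poisson counting process of rate one, then for all $a,b\ge0$,
$$g(a,b)=\mathbb P(\Pi(a)\ge1,\ \Pi(b)\le1),$$
$$\Phi(a,b)=\mathbb P(\Pi(a)\ge1,\ \Pi(b)\ge2)+\mathbb P(\Pi(b)\ge1,\ \Pi(a)\ge2).$$
Thus, whenever $-t$ is not an atom of $Y$,
$$\mathbb P\big(\psi(Y_1,\dots,Y_{\hat D})>t\big)=g(a(t),a(-t)).\tag{11}$$
The identity $(x+y)_+=\int\mathbf 1\{x>t,\ y>-t\}\,dt$ gives
$$B(\mu)=\frac12\int_{-K-1/2}^{K+1/2}\Big(\Phi(a(t),a(-t))-\frac{a(t+1)a(-t)}c\Big)dt,\tag{12}$$
since the integrand vanishes outside this range.

Split the range into consecutive open intervals $I_0,\dots,I_{2m+1}$ of length $1/2$. For $0<\theta<1/2$ and $0\le k\le m$, define
$$\tau_{2k}=-K-\tfrac12+k+\theta,\qquad \tau_{2k+1}=-K+\tfrac12+k-\theta .$$
As $\theta$ varies, $\tau_j$ sweeps out $I_j$. Also $\tau_{j+2}=\tau_j+1$ and $\tau_{2m+1-j}=-\tau_j$.

Put $s_j(\theta)=a(\tau_j)$, so that $s_0=s_1=c$. For $j\le2m-1$, the event $Y>\tau_{j+2}$ is the event $X>\tau_j$. So (11) shows that $s(\theta)\in\mathcal S_m(c)$ for all but countably many $\theta$. By (12),
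$$B(\mu)=2\int_0^{1/2}A(s(\theta))\,d\theta\ge f_m(c).$$

Conversely, let $s\in\mathcal S_m(c)$. Define a law for $Y$ on $\frac12\mathbb Z\cap[\frac12-K,\frac12+K]$ by $c\,\mathbb P(Y>t)=s_j$ for $t\in I_j$. Let $\mu$ be the law of $X=\psi(Y_1,\dots,Y_{\hat D})$. By (1) and (11), the truncation of $1+X$ has the law of $Y$. So $\mu$ is a $K$-fixed point, and (12) gives $B(\mu)=A(s)$. Therefore $B(\mu^*)=f_m(c)$.

**The remaining claims.** Monotonicity in the penalty gives $f_{m+1}\le f_m$. The sequence $s(\theta)$ obtained from $\mu^*$ satisfies $c\,\mathbb P_{\mu^*}(M=K)\le s_{2m+1}(\theta)$. So (10) gives the upper bound on $f_m-f_{m+1}$.

Deleting an edge decreases $\mathrm{LP}_K$ by between $0$ and $2+4K$, as one sees by setting $x$ to zero at both endpoints. Coupling $G(n,c/n)$ for different values of $c$ shows that $f_m$ is Lipschitz. ∎

### 5.2 Uniform decay

Sprinkling changes $c$, so we must rule out jumps of $\lim_mf_m$. The next lemma does this.

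**Lemma 11.** For every compact $J\subset(1,\infty)$ there are $C,\zeta>0$ such that $s_{2m+1}\le Ce^{-\zeta m}$ for all $c\in J$, $m\ge0$ and $s\in\mathcal S_m(c)$.

*Proof.* Since $g(a,b)>0$ whenever $a>0$, all the $s_j$ are positive. Put $t=\lfloor m/2\rfloor$, $\gamma=\log c$ and $\phi(u)=(1+u)e^{-u}$. For $0\le k\le t$, define
$$u_k=s_{2m+1-2(t-k)},\qquad v_k=s_{2(t-k)},\qquad y_k=v_k-\gamma,\qquad \Delta_k=c\big(\phi(u_k)-\phi(\gamma)\big).$$
Then $u_k\le v_k$, the $u_k$ are nonincreasing, the $y_k$ are nondecreasing, and $y_t=c-\log c>0$. The equations (1) give
$$u_{k+1}=u_ke^{-y_k}\quad(0\le k<t),\qquad \Delta_k=y_{k-1}-1+e^{-y_k}\quad(1\le k\le t).\tag{13}$$
The first equation shows that every $y_k$ is nonnegative. The second then gives
$$-y_k\le\Delta_k\le y_k^2/2 .\tag{14}$$

The function $\phi$ is strictly decreasing on $[0,\infty)$, with negative derivative on $(0,\infty)$. By compactness there are $\alpha>0$ and $0<\delta\le\min(1,\alpha)$, depending only on $J$, such that:

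* if $u\ge0$ and $c|\phi(u)-\phi(\gamma)|\le\delta$, then $u\in[\gamma/2,2\gamma]$;
* $c\big(\phi(ue^{-y})-\phi(u)\big)\ge\alpha y$ for $u\in[\gamma/2,2\gamma]$ and $0\le y\le1$.

Fix an integer $r>1/\alpha$. We may assume that $t\ge r+2$, since smaller $m$ can be absorbed into $C$. We claim that $y_{r+1}>\delta$.

Suppose not. By (14), $|\Delta_k|\le\delta$ for $1\le k\le r+1$. The two properties above and (13) then give $\Delta_{k+1}-\Delta_k\ge\alpha y_k$ for these $k$. Summing,
$$-y_1+\alpha\sum_{k=1}^{r+1}y_k\le\Delta_{r+2}\le y_{r+1}-1+e^{-y_{r+1}}\le\frac{y_{r+1}^2}{2}\le\alpha y_{r+1}.$$
Hence $\alpha ry_1\le y_1$, which forces $y_0=y_1=0$.

If $y_{k-1}=y_k=0$ with $1\le k<t$, then (13) gives $\Delta_k=0$ and $u_{k+1}=u_k$. So $\Delta_{k+1}=0$, and therefore $y_{k+1}=0$. By induction $y_t=0$, a contradiction. This proves the claim.

It follows from (13) that $s_{2m+1}=u_t\le c\,e^{-\delta(t-r-1)}$. ∎

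### 5.3 Completion of the proof

By Lemmas 10 and 11, the continuous functions $f_m$ decrease to a limit $f$, exponentially fast and uniformly on compact subsets of $(1,\infty)$. So $f$ is continuous.

Lemma 5(a), with $H=G$, gives $L_{\rm p}(G)/n\le f_m(c)+o_p(1)$ for every $m$. Hence $L_{\rm p}(G)/n\le f(c)+o_p(1)$.

For the lower bound, fix $c_1\in(1,c)$. The upper bound and [1] show that $f(c_1)>0$. Fix $0<\delta<\min(1/10,f(c_1))$, and put $q=(c-c_1)/n$. We may assume that $G$ contains the union of independent copies of $G(n,c_1/n)$ and $G(n,q)$.

Let $\ell$ be a large fixed integer. Since $f_{2\ell}\ge f$, Lemmas 5(b) and 10 and equation (4) show that $G(n,c_1/n)$ whp contains
$$r=\lfloor(f(c_1)-\delta)n/\ell\rfloor$$
disjoint $\ell$-vertex paths. Apply Lemma 6 with these paths as the trees and with $a=\lfloor\delta\ell\rfloor$. The limit of $qa^2r$ as $n\to\infty$ grows linearly in $\ell$, so it exceeds $2\delta^{-2}$ when $\ell$ is large. Therefore, whp,
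$$L(G)/n\ge(1-6\delta)(f(c_1)-\delta)-o(1).$$
Let $\delta\to0$ and then $c_1\uparrow c$. By the continuity of $f$, we get $L(G)/n\ge f(c)-o_p(1)$. Since $L\le L_{\rm p}+1$, Theorem 2 follows. ∎
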